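\documentclass[10pt]{article}
\usepackage[a4paper,total={5.7in,9.2in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Ric}{\mathsf{Ric}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}

\title{On manifolds with positive Ricci curvature and flat tangent cone at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every flat cone $\bb R^4/\Gamma$ with an isolated singularity is the tangent cone at infinity of a complete smooth $4$-manifold with non-negative Ricci curvature. This answers a question of Zhou. Unless $\Gamma$ is conjugate to a subgroup of $SU(2)$, the Ricci curvature can be taken strictly positive, with integrable scalar curvature.

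We deduce that every compact Riemannian $4$-orbifold with isolated singularities is a non-collapsed Ricci limit space, with an arbitrarily small loss in the lower Ricci bound and with convergence of the scalar curvature measures.

In every dimension $n\geq4$ we obtain manifolds with positive Ricci curvature and Euclidean volume growth whose tangent cone at infinity is flat, and for which Yau's normalized integral of the scalar curvature tends to zero.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g,p)$ be a complete Riemannian manifold with $\Ric\geq0$, and let $\R$ be its scalar curvature. A problem of Yau \cite{Yau} concerns the size of
\begin{equation}\label{yau}
r^{2-n}\int_{B_r(p)}\R\,d\Vol
\end{equation}
as $r\to\infty$. Naber \cite{Naber} conjectured a local bound in the non-collapsed setting, and proposed to use it to define a scalar curvature measure on Ricci limit spaces. In this direction, Cucinotta and Mondino \cite{CM} proved that the average of $|\R|^s$, $s<1$, tends to zero on balls converging to a Euclidean ball. They also showed that slow decay of the curvature lowers the dimension of the tangent cones at infinity. Since then, Gromov's volume growth conjecture has been proved \cite{Ge,KZ,Ant}, the quantity \eqref{yau} has been shown to be unbounded on some collapsed manifolds \cite{HZ,Xu}, and Naber's bound has been established in the K\"ahler case \cite{JL}.

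These results ask how much scalar curvature a limit space can carry. We study the opposite question: must positive Ricci curvature leave a trace in the limit? Suppose that $M$ has Euclidean volume growth and that a tangent cone at infinity is Ricci-flat. If the cone is $\bb R^n$, then $M$ is flat by Colding's volume convergence theorem \cite{Col}. If $M$ is K\"ahler and its curvature decays quadratically, then $M$ is Ricci-flat by a theorem of Liu \cite{Liu}.

A related problem is to decide which Ricci-flat cones occur at all. In dimension four, Bru\`e, Pigati and Semola showed that the cross-section of a tangent cone at infinity is homeomorphic to a spherical space form $S^3/\Gamma$ (see \cite{Sem}). Zhou \cite{Zhou} realized every $S^3/\Gamma$, with a round metric of some radius $\delta(\Gamma)\leq1$, and asked for which groups the optimal radius is $1$ \cite[Question 1.2]{Zhou}. Radius $1$ corresponds to the flat cone $\bb R^4/\Gamma$. To our knowledge, the only cases known so far come from Ricci-flat metrics: the subgroups of $SU(2)$ \cite{Kro}, and the cyclic groups arising from quotients of these examples \cite{Suv}. For the other groups, de Borbon and Spotti \cite{dBS} constructed Ricci-flat metrics that are singular along compact surfaces.

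Our main result answers both questions. We call a complete $4$-manifold \emph{ALE with group $\Gamma$} if, outside a compact set, it is diffeomorphic to $\{|x|>R\}/\Gamma$ and its metric is $g_e+O(r^{-4})$. Here $g_e$ is the Euclidean metric and $r=|x|$; we extend $r$ to a smooth positive function on the manifold.

\begin{thm}\label{main}
Let $\Gamma\subset O(4)$ be a finite group acting freely on $S^3$. There exists a simply connected ALE manifold $(M^4,g)$ with group $\Gamma$ and $\Ric\geq0$. If $\Gamma$ is not conjugate in $O(4)$ to a subgroup of $SU(2)$, then it can be chosen so that
\begin{equation}\label{decay}
C^{-1}r^{-13/2}g\leq\Ric\leq Cr^{-13/2}g\quad\text{on }M .
\end{equation}
\end{thm}

Thus the optimal radius is $1$ for every $\Gamma$, and it is attained. Moreover, Liu's theorem has no Riemannian counterpart. The smallest new example is the minimal resolution of $\bb C^2/\bb Z_5$, where $\bb Z_5$ acts with weights $(1,2)$. We do not know whether a non-trivial subgroup of $SU(2)$ can occur with $\Ric>0$.

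Theorem \ref{main} supplies the local models needed to smooth orbifolds.

\begin{thm}\label{orb}
Let $(X^4,g)$ be a compact Riemannian orbifold with isolated singularities and $\Ric\geq K$. There exist closed manifolds $(M_i^4,g_i)$ with $\Ric\geq K-1/i$ that converge to $X$ in the Gromov--Hausdorff sense, and smoothly away from the singular points. Moreover, $\R_{g_i}\,d\Vol_{g_i}$ converges weakly to $\R_g\,d\Vol_g$.
\end{thm}

If $K>0$, rescaling gives $\Ric_{g_i}\geq K$. For instance, every spherical suspension $S^4/\Gamma$ of a space form $S^3/\Gamma$ is a limit of smooth manifolds with $\Ric\geq3$. By contrast, there are obstructions to smoothing Einstein orbifolds through Einstein metrics \cite{Biq,Ozu}.

Finally, the phenomenon persists in higher dimensions.

\begin{thm}\label{high}
Let $n\geq4$, and let $(M^4,g)$ be an ALE manifold with group $\Gamma$ satisfying \eqref{decay}. Then $M\times\bb R^{n-4}$ carries a complete metric with bounded curvature, positive Ricci curvature and Euclidean volume growth, whose tangent cone at infinity is $(\bb R^4/\Gamma)\times\bb R^{n-4}$. The quantity \eqref{yau} is $O(r^{-2})$, and $\Ric\geq\epsilon\,\R\,g$ for some $\epsilon>0$.
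\end{thm}

In particular, no positive lower bound for \eqref{yau} holds when $n\geq4$, even under Euclidean volume growth. The last assertion is a by-product of \eqref{decay}. It shows that the rigidity of non-collapsed PIC1-pinched manifolds \cite{DSS} does not extend to Ricci pinching; see \cite{Ni} for the pinching problem and \cite{DJ} for the K\"ahler case.

The proof starts from Gibbons--Hawking metrics with cone angles less than $2\pi$ along a chain of spheres. These are the toric cases of the metrics in \cite{dBS}. A first-order variation of the Ricci tensor of a Ricci-flat metric must satisfy the Bianchi identity, and stationary $2$-varifolds provide non-negative solutions of this identity. The main new observation is that, where two spheres of the chain cross, one can attach to them a stationary network of tori and catenoids. Averaging such networks gives a solution that is positive definite on an open set. The remaining obstructions to solving the linearized equation are finitely many. We remove them by changing the cone angles slightly, and then smooth the cone singularities.

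The method of spreading positive Ricci curvature by conformal changes is due to Aubin and Ehrlich \cite{Aub,Ehr}. The passage from cyclic to general groups follows the resolution of the singularity, as in \cite{Zhou}, and uses matched expansions of the kind in \cite{Biq}.

Section \ref{S2} collects preliminaries. Section \ref{S3} contains two smoothing results. In Section \ref{S4} we deform the Gibbons--Hawking metrics, and in Section \ref{S5} we prove the three theorems.

\section{Preliminaries}\label{S2}

Orbifolds are connected, four-dimensional, and have isolated singular points, where smoothness is understood in a local cover. The letters $c,C$ denote positive constants that may change from line to line. An expansion with remainder $O(r^{-a})$ includes the bounds $O(r^{-a-j})$ on the $j$-th derivatives. We fix
\[
q=9/2,\qquad w=r^{-q-2},
\]
and a smooth cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

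\subsection{Conformal changes}

For a function $F$, set $\cC(F)=2\nabla^2F+(\Delta F)g$. In dimension four,
\begin{equation}\label{conf}
\Ric(e^{-2F}g)=\Ric(g)+\cC(F)+2\,dF^2-2|dF|^2g .
\end{equation}
On $\bb R^4\setminus\{0\}$, the radial and tangential eigenvalues of $\cC(r^{-a})$ are
\begin{equation}\label{eig}
3a^2r^{-a-2}\qquad\text{and}\qquad a(a-4)r^{-a-2}.
\end{equation}
Both are positive for $a=q$. The next lemma is a version of the deformation in \cite{Aub,Ehr}.

\begin{lemma}\label{spread}
Let $(N,g)$ be an orbifold and let $U\subset N$ be open and non-empty.
\begin{enumerate}
\item For a regular point $y$ and small $\delta$, there is a function $\Psi_y$ of $d_y=d(y,\cdot)$, smooth away from $y$ and supported in $\overline{B}_\delta(y)$, such that $\Psi_y-d_y^{-q}$ is constant near $y$ and $\cC(\Psi_y)>0$ on $B_\delta(y)\setminus\{y\}$.
\item For every compact $K\subset N$ there is $F\in C_c^\infty(N)$ with $\cC(F)\geq0$ on $N\setminus U$ and $\cC(F)>0$ on $K\setminus U$.
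\item If $N$ is ALE, there is a smooth $F$, equal to $r^{-q}$ outside a compact set, with $\cC(F)\geq cwg$ on $N\setminus U$.
\end{enumerate}
If a compact group of isometries preserves the data, then $F$ can be chosen invariant.
\end{lemma}

\begin{proof}
Let $\zeta$ be non-increasing, equal to $1$ near $0$, and positive exactly on $[0,\delta)$. Define $\Psi_y=\Psi(d_y)$ by $\Psi'(s)=-qs^{-q-1}\zeta(s)$ and $\Psi(\delta)=0$. The term containing $\zeta'$ is non-negative, so \eqref{eig} gives
\[
\cC(\Psi_y)\geq q(q-4-Cd_y^2)\,\zeta\, d_y^{-q-2}g .
\]
This proves 1, with $\delta$ locally uniform in $y$.

For 2, let $\mathcal F$ be the convex cone of functions $F\in C_c^\infty(N)$ with $\cC(F)\geq0$ off $U$. Let $A$ be the union of $U$ and of the sets $\{\cC(F)>0\}$, $F\in\mathcal F$. This set is open. Given $x\in\overline A\setminus A$, choose a regular point $y\in A$ with $x\in B_\delta(y)$, and make $\Psi_y$ smooth by changing it in a tiny ball around $y$. If $x$ is singular, do this in a local cover and sum over the local group. Either the tiny ball lies in $U$, or we can add a large multiple of an element of $\mathcal F$ with $\cC>0$ on it. In both cases we find $x\in A$, a contradiction. Hence $A=N$, and 2 follows by compactness.

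For 3, cut off $r^{-q}$ and add a large multiple of a function given by 2. Invariance is obtained by averaging.
\end{proof}

\subsection{Edge metrics}

Let $E_j$ be finitely many surfaces that meet transversally, at most two at a point. Suppose that each $E_j$ is the fixed set of a circle action defined near it, with generator $\xi_j$, and that these actions commute. We assume that near a point of $E_j$ there are coordinates $(se^{i\theta},y)\in\bb C\times\bb R^2$ with $\xi_j=\partial_\theta$. At a crossing, the second coordinate is $te^{i\theta'}$ and the second generator is $\partial_{\theta'}$. We write $E=\bigcup_jE_j$.

\begin{definition}
An \emph{edge metric} with angles $2\pi\beta_j$ is a smooth metric on the complement of $E$ with the following property. In each chart as above, it is obtained from a smooth rotation-invariant metric by substituting $\beta_j\theta$ for the angle $\theta$ around $E_j$ (and similarly for $\theta'$ at a crossing).
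\end{definition}

Curvature bounds for an edge metric refer to the complement of $E$.

We shall need to vary the angles. An \emph{angular form} for a compact $E_j$ is a $1$-form $\vartheta_j$, smooth off $E_j$ and supported near it, which is invariant under the circle actions and satisfies two conditions:
\begin{itemize}
\item $\vartheta_j-d\theta$ is smooth in the charts along $E_j$;
\item $\vartheta_j(\xi_i)=\delta_{ij}$ near $E_i$, for every $i$.
\end{itemize}
Such forms are obtained by patching the local forms $d\theta$ with an invariant partition of unity. For small $\nu=(\nu_j)$ and an edge metric $g$, set
\[
\Theta_\nu=I+\sum_j\nu_j\,\xi_j\otimes\vartheta_j,\qquad g^\nu=g(\Theta_\nu\,\cdot\,,\Theta_\nu\,\cdot\,).
\]
In a chart, $\Theta_\nu=S_\nu D_\nu$. Here $D_\nu$ is the differential of the substitution $\theta\mapsto(1+\nu_j)\theta$, and $S_\nu$ is the smooth invariant endomorphism obtained by replacing $\vartheta_j$ with $\vartheta_j-d\theta$. Therefore $g^\nu$ is an edge metric with angles $2\pi\beta_j(1+\nu_j)$, and its local smooth representatives depend smoothly on $\nu$ and on those of $g$.

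Suppose now that $g_0$ is smooth and Ricci-flat. Let $\cL$ be the linearization of $\Ric$ at $g_0$, and let $Bh=\operatorname{div}h-\frac12d\tr h$. With $\Delta_L=\Delta+2\mathrm{Rm}$ the Lichnerowicz Laplacian, we have \cite{Bes}
\begin{equation}\label{lin}
\cL h=-\tfrac12\Delta_Lh+\nabla^{\rm sym}Bh,\qquad B\cL=0,\qquad B\Delta_L=\Delta B,\qquad \cL(-2Fg_0)=\cC(F).
\end{equation}
Let $\sigma(\nu)$ be the derivative of $\Ric(g_0^{\lambda\nu})$ at $\lambda=0$. In a chart, $\Ric(g^\nu)=D_\nu^*\Ric(S_\nu^*g)$. It follows that $\sigma(\nu)$ extends to a smooth compactly supported tensor with $B\sigma(\nu)=0$. It also follows that, for small smooth invariant $h$,
\begin{equation}\label{taylor}
\big|\Ric\big((g_0+h)^\nu\big)-\cL h-\sigma(\nu)\big|\leq C\big(|\nu|^2+\|h\|_{C^2}^2\big)
\end{equation}
on compact sets, uniformly up to $E$.

\subsection{Gibbons--Hawking orbifolds}\label{GH}

Let $0=a_0<a_1<\dots<a_k=1$ be rational, and put $m_i=a_i-a_{i-1}$. Choose $z_1<\dots<z_k$ with $\sum m_iz_i=0$. On the half-plane $\mathcal H=\{(\varrho,z):\varrho\geq0\}$, set
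\[
d_i=\sqrt{\varrho^2+(z-z_i)^2},\qquad V=\sum_i\frac{m_i}{2d_i},\qquad W=\sum_i\frac{m_i(z-z_i)}{2d_i}.
\]
The Gibbons--Hawking metric \cite{GH} is
\[
g_0=V(d\varrho^2+dz^2+\varrho^2d\phi^2)+V^{-1}(d\psi+Wd\phi)^2 .
\]
We identify the span of $\partial_\phi,\partial_\psi$ with $\bb R^2$ through the basis $e_1=\partial_\phi+\frac12\partial_\psi$, $e_2=\partial_\phi-\frac12\partial_\psi$. The points $z_i$ divide the axis $\{\varrho=0\}$ into intervals numbered $0,\dots,k$. On the $j$-th interval $W=a_j-\frac12$, so the Killing field
\[
v_j=(1-a_j)e_1+a_je_2
\]
vanishes there. Its length equals the distance from the axis, to first order. Near the $j$-th interval, the metric is smooth in polar coordinates in which $v_j$ is the unit rotation. Near the point $z_i$, it is smooth in double polar coordinates whose angles are dual to $v_{i-1},v_i$.

Let $D$ be a common denominator of the $a_j$. Dividing the angles by $2\pi$ times the lattice spanned by $e_1$ and $(e_1-e_2)/D$ gives a complete hyperk\"ahler orbifold $N$. We use the following standard facts.
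\begin{itemize}
\item A $2$-torus $T$ acts isometrically on $N$, with quotient $\mathcal H$. The map $\iota:(\phi,\psi)\mapsto(-\phi,-\psi)$ is also an isometry.
\item The field $\partial_\phi$ preserves one K\"ahler form $\omega_1$ and rotates the other two.
\item Over the bounded intervals lie spheres $E_1,\dots,E_{k-1}$, which are holomorphic for $\omega_1$. The orbifold $N$ retracts onto their union $E$. We take $\xi_j=v_j$.
\item Define $(x_1,x_2)\in\bb C^2$ by $\varrho=|x_1x_2|$, $2z=|x_1|^2-|x_2|^2$, with $\arg x_1,\arg x_2$ dual to $e_1,e_2$. Since $\sum m_iz_i=0$, the multipole expansion of $V$ shows that $g_0-g_e$ is a tensor homogeneous of degree $-4$, up to $O(r^{-6})$.
\end{itemize}
For $k=2$, $a_1=\frac12$ and $D=2$, we obtain the Eguchi--Hanson manifold. It has an isometric action of $U(2)/\{\pm I\}$, and $\partial_\phi$ generates the centre.

\section{Smoothing edges and orbifold points}\label{S3}

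\begin{proposition}\label{edge}
Let $g$ be an edge metric with angles less than $2\pi$ along a compact set $E$. Suppose that $\Ric\geq\delta g$ on a neighbourhood $\Omega$ of $E$, for some $\delta>0$. Then there is a smooth metric that equals $g$ outside a compact subset of $\Omega$ and has $\Ric>0$ on $\Omega$. It is invariant under any compact group of isometries that permutes the fields $\pm\xi_j$.
\end{proposition}

\begin{proof}
Set $s_j=|\xi_j|/\beta_j$. This function can be used as the radial coordinate $s$ in each chart along $E_j$. We fix finitely many charts covering $E$, and work in one of them.

A smooth rotation-invariant symmetric tensor is a combination, with smooth invariant coefficients, of $ds^2+s^2d\theta^2$ and of products of the forms $s\,ds$, $s^2d\theta$, $dy^1$, $dy^2$. For the smooth representative of $g$, the first coefficient is $1+O(s^2)$ by our choice of $s$. Hence
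\[
g=g^0+Q,\qquad g^0=ds^2+\beta_j^2s^2d\theta^2+|dy|^2,
\]
where $Q$ is a quadratic expression in these four forms with smooth invariant coefficients. At a crossing with $E_i$, the last term of $g^0$ is $dt^2+\beta_i^2t^2d\theta'^2$, and $t\,dt$, $t^2d\theta'$ replace $dy^1,dy^2$.

Choose non-decreasing functions $\zeta_j$, equal to $\beta_j$ near $0$ and to $1$ on $[1,\infty)$. For small $\eta>0$, define
\[
g_\eta=g-\sum_j\big(1-\zeta_j(s_j/\eta)^2\big)\,ds_j^2=g^0_\eta+Q .
\]
This is a smooth metric, uniformly equivalent to $g$. The model $g_\eta^0$ is a product of two surfaces of non-negative curvature. With respect to $g^0_\eta$, the forms $s\,ds$ and $s^2d\theta$ have size at most $Cs$, their first derivatives are bounded by $C$, and their second derivatives by $C/\eta$. Thus $|\nabla Q|\leq C$ and $|\nabla^2Q|\leq C/\eta$. Consequently
\begin{equation}\label{loss}
\Ric(g_\eta)\geq-C\eta^{-1}g_\eta\quad\text{on }\bigcup_j\{s_j\leq\eta\},
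\end{equation}
and $g_\eta=g$ elsewhere.

We absorb this loss by a conformal change. Put $\bar s_j=(s_j^2+\eta^2)^{1/2}$, and define $\Phi_j$ by
\[
\Phi_j(0)=0,\qquad\Phi_j'(s)=\zeta_j(s/\eta)\,s\,(s^2+\eta^2)^{-5/8}.
\]
The $g_\eta^0$-Hessian of $\Phi_j(s_j)$ has angular eigenvalue $a=\zeta_j^{-1}\bar s_j^{-5/4}$ and radial eigenvalue between $-a/4$ and $a$. Its other eigenvalues vanish. Hence $\cC(\Phi_j)\geq\frac14a\,g^0_\eta$ for the model metric.

The components of $Q$ involving the $(s,\theta)$-plane are $O(s_j)$, the two connections differ by a bounded tensor, and $|d\Phi_j|\leq C\bar s_j^{-1/4}$. So there is $s_0>0$ such that, for all small $\eta$,
\[
\cC_{g_\eta}(\Phi_j)\geq\tfrac18\,\bar s_j^{-5/4}g_\eta\quad\text{on }\{s_j\leq s_0\}.
\]
We take $s_0$ so small that the sets $\{s_j\leq 2s_0\}$ are compact in $\Omega$. Let $F=\kappa\sum_j\chi(s_j/s_0)\Phi_j(s_j)$. For small $\kappa$, equation \eqref{conf} gives
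\[
\Ric(e^{-2F}g_\eta)\geq\Ric(g_\eta)+\kappa\Big(\frac1{16}\sum_j\bar s_j^{-5/4}\,\mathbf 1_{\{s_j\leq s_0\}}-C\Big)g_\eta ,
\]
with $C$ independent of $\kappa$ and $\eta$. First fix $\kappa$ with $C\kappa<\delta$. Then take $\eta$ so small that the term of order $\kappa\eta^{-5/4}$ dominates \eqref{loss}. The construction involves only the functions $s_j$, so it can be made invariant.
\end{proof}

\begin{proposition}\label{point}
Let $p$ be a singular point of an orbifold $(X,g)$, with local group $\Gamma$ and with $\Ric\geq K$ near $p$. Suppose that there is an ALE manifold $(M,\bar g)$ with group $\Gamma$ and $\Ric\geq0$. For every $\delta>0$, one can replace a small neighbourhood of $p$ by a large compact domain of $M$, so that the new metric is smooth there and has $\Ric\geq K-\delta$ there. As $\delta\to0$, the new metrics converge to $g$ in the Gromov--Hausdorff sense and smoothly away from $p$, and their scalar curvature measures converge weakly.
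\end{proposition}

\begin{proof}
We first construct a function $u$ on $M$ with bounded gradient and $\cC(u)\geq cr^{-1}\bar g$. For $R$ large, $\cC(r)\geq cr^{-1}\bar g$ on $\{r\geq R\}$. Let $\Phi$ be convex, zero exactly on $[0,R]$, and with $\Phi'=1$ near infinity. Then $\cC(\Phi(r))\geq c\Phi'r^{-1}\bar g$. It suffices to add to $\Phi(r)$ a small multiple of the function in Lemma \ref{spread}.2, for the compact set $\{r\leq R+1\}$ and $U=\{R+1<r<R+2\}$.

In normal coordinates at $p$, write $g=g_e+Q$ with $Q=O(r^2)$, for $r\leq2r_1$. Let $\bar g_\epsilon=\epsilon^2\bar g$, with the asymptotic coordinates and $r$ multiplied by $\epsilon$. Define
\[
g_\epsilon=\begin{cases}\bar g_\epsilon+\big(1-\chi(r/(R\epsilon))\big)Q& r\leq r_1,\\ g+\chi(r/r_1)(\bar g_\epsilon-g_e)& r\geq r_1.\end{cases}
\]
Then $|\Ric(g_\epsilon)-\Ric(\bar g_\epsilon)|\leq C$ for $r\leq r_1$, and $g_\epsilon\to g$ smoothly away from $p$. For $F=\kappa\epsilon\chi(r/r_1)u$, equation \eqref{conf} gives
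\[
\Ric(e^{-2F}g_\epsilon)\geq\Ric(g_\epsilon)+\kappa\big(cr^{-1}\mathbf 1_{\{r\leq r_1\}}-C\big)g_\epsilon .
\]
For a small constant $c'$, the right-hand side exceeds $(K+1)g_\epsilon$ on $\{r\leq c'\kappa\}$. On the rest of $\{r\leq 2r_1\}$ it is at least $(K-C\kappa-o(1))g_\epsilon$ as $\epsilon\to0$. Choosing $\kappa$ and then $\epsilon$ small gives the curvature bound and the convergence of the metrics.

Finally, near $p$ the new Ricci tensor is bounded by $C(\epsilon^4r^{-6}+r^{-1})$, and $r\geq c\epsilon$. Its integral over $\{r\leq t\}$ is therefore at most $C(\epsilon^2+t^3)$. So no scalar curvature concentrates at $p$.
\end{proof}

\section{Deforming Gibbons--Hawking metrics}\label{S4}

Throughout this section, $(N,g_0)$ is as in Section \ref{GH}.

\subsection{A stationary network at a crossing}\label{S41}

In this subsection $k\geq3$, so that $E_1$ and $E_2$ meet at a point $o$. We write $G$ for the group generated by $T$ and $\iota$.

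\begin{proposition}\label{network}
There is a compactly supported $G$-invariant measure $\mu_0$ on $N$, with values in the non-negative symmetric $2$-tensors, such that:
\begin{enumerate}
\item $B\mu_0=0$ in the sense of distributions;
\item $\mu_0\geq cg_0\,d\Vol$ on a non-empty open set;
\item $|\mu_0|(B_\delta(x))\leq C\delta^2$ for all $x$ and all $\delta\leq1$. For $x$ in a compact subset $K$ of $N\setminus E$, the bound improves to $C_K\delta^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi_P$ be the orthogonal projection onto a $2$-plane $P$, viewed as a symmetric tensor. To a $2$-varifold $\mathbf V$ we associate the non-negative tensor measure $\mu=\int\pi_{P^\perp}\,d\mathbf V$. Since $\pi_{P^\perp}-\frac12(\tr\pi_{P^\perp})g_0=-\pi_P$, we have $B\mu=0$ precisely when $\mathbf V$ is stationary.

\textbf{Step 1: invariant varifolds.} The first variation of a $G$-invariant varifold need only be tested on $G$-invariant vector fields $X$. Such a field is orthogonal to the orbits of $T$. It descends to a field on $\mathcal H$ that is tangent to the axis and vanishes at the points $z_i$. We give $\mathcal H$ the quotient metric $\gamma=V(d\varrho^2+dz^2)$, and use two kinds of varifolds.

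For an interior point $y\in\mathcal H$, let $[y]$ be the orbit over $y$, normalized to have unit mass. The area of an orbit is proportional to $\varrho$, so the first variation of $[y]$ is $X(\log\varrho)(y)$.

For a unit speed curve $\alpha$ in $\mathcal H$ and $v\in\bb R^2$, let $[\alpha,v]$ be the varifold whose planes are spanned by $v$ and the horizontal lift of $\dot\alpha$. Its mass is $|v|$ times arclength, spread uniformly over the orbits. The divergence of $X$ along such a plane is $\langle\nabla_{\dot\alpha}X,\dot\alpha\rangle+X(\log|v|)$. So the first variation is that of $\int_\alpha|v|$. If $\alpha$ is a geodesic of $|v|^2\gamma$, or a segment of the axis, it reduces to the boundary term
\begin{equation}\label{bdry}
|v|\langle X,\dot\alpha\rangle\Big|_{\rm initial\ point}^{\rm final\ point}.
\end{equation}

\textbf{Step 2: the network.} Under rescaling at $o$, the data converge smoothly to those of flat $\bb C^2$. The limit of $\mathcal H$ is the Euclidean quadrant $\{s,t\geq0\}$, with $|v_1|=s$, $|v_2|=t$, and $\varrho$ proportional to $st$. The spheres $E_1,E_2$ correspond to $\{s=0\}$ and $\{t=0\}$. At the point $y=(1,1)$, consider the unit vectors
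\[
n_1=\tfrac12(\sqrt3,-1),\qquad n_2=\tfrac12(-1,\sqrt3).
\]
The gradient of $\log\varrho$ at $y$ is $(1,1)$, so
\begin{equation}\label{balance}
\nabla\log\varrho(y)=c_1n_1+c_2n_2,\qquad c_1,c_2>0 .
\end{equation}
The geodesic $\alpha_1$ of $s^2(ds^2+dt^2)$ leaving $y$ in the direction $n_1$ is the catenary $s=\frac12\cosh(2(t_0-t))$, for some $t_0>1$. It reaches $\{t=0\}$ transversally, and $s$ is strictly increasing along it, including at the endpoint. Symmetrically, the geodesic $\alpha_2$ of $t^2(ds^2+dt^2)$ with direction $n_2$ reaches $\{s=0\}$.

These are open conditions. Hence there are a small disc $\mathcal D\subset\mathcal H$ close to $o$ and smooth unit fields $n_1,n_2$ near $\overline{\mathcal D}$ with the following properties for every $y\in\overline{\mathcal D}$. Equation \eqref{balance} holds. The geodesic $\alpha_1$ of $|v_1|^2\gamma$ from $y$ in the direction $n_1$ ends transversally on the interval under $E_2$, and the tangential component of its final velocity points away from $o$. The same holds for $\alpha_2$, with the indices exchanged.

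By \eqref{bdry} and \eqref{balance}, the first variation of
\[
[y]+\frac{c_1}{|v_1|(y)}[\alpha_1,v_1]+\frac{c_2}{|v_2|(y)}[\alpha_2,v_2]
\]
has no term at $y$. At the endpoint of $\alpha_1$ the field $X$ is tangent to the axis. The term there is thus a positive multiple of the component of $X$ pointing away from $o$.

Let $\alpha_1'$ be the segment of the axis from this endpoint to the far end of the interval under $E_2$. Since this interval is bounded and $X$ vanishes at its far end, \eqref{bdry} shows that a \emph{positive} multiple of $[\alpha_1',v_1]$ cancels the term. We treat the endpoint of $\alpha_2$ in the same way. The result is a compactly supported stationary varifold $\mathbf V_y$.

\textbf{Step 3: averaging.} Let $\mu_0$ be the tensor measure associated with $\int_{\mathcal D}\mathbf V_y\,dy$. Then 1 holds.

Let $\mathcal D'\Subset\mathcal D$ be a smaller disc. For small $\ell$, the maps $y\mapsto\alpha_i(\ell)$ are $C^1$-close to the identity. So the averages of $[y]$, $[\alpha_1,v_1]$ and $[\alpha_2,v_2]$ all have density bounded below over $\mathcal D'$. The first contributes the projection onto the horizontal plane. The other two contribute at least the projections onto the vertical lines orthogonal to $v_1$ and to $v_2$. These lines are distinct, which proves 2.

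Each $\mathbf V_y$ is a weighted average over $T$ of finitely many compact surfaces with boundary, and these surfaces vary in a compact family. This gives the first bound in 3. Away from $E$, the varifolds $[\alpha_i,v_i]$ are carried by hypersurfaces, with locally bounded density, and the average of $[y]$ has bounded density. This gives the second bound.
\end{proof}

\begin{proposition}\label{source}
There are a smooth rapidly decreasing tensor $\mu$ with $B\mu=0$, and a smooth function $F$ equal to a positive multiple of $r^{-q}$ near infinity, both $G$-invariant, such that
\[
\mu+\cC(F)\geq cwg_0\quad\text{on }N .
\]
\end{proposition}

\begin{proof}
For $0<\tau\leq1$, let $\mu_\tau=e^{\tau\Delta_L}\mu_0$. It is smooth, invariant and rapidly decreasing. By \eqref{lin}, $B\mu_\tau=0$.

Let $P_\tau$ be the scalar heat semigroup. The semigroup $e^{\tau\Delta}$ of the rough Laplacian preserves non-negativity of symmetric tensors, and it is dominated by $P_\tau$. Since $\mathrm{Rm}$ is bounded, Duhamel's formula gives
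\[
|\mu_\tau-e^{\tau\Delta}\mu_0|\leq\mathcal E_\tau:=C\tau P_\tau|\mu_0| .
\]
By Proposition \ref{network}.2, there are an invariant open set $U\neq\emptyset$ and $c_0>0$ such that, for small $\tau$,
\[
\mu_\tau\geq(c_0\mathbf 1_U-\mathcal E_\tau)g_0 .
\]
The kernel of $P_\tau$ is at most $C\tau^{-2}e^{-d^2/(C\tau)}$. Proposition \ref{network}.3 then implies two facts. First, $\mathcal E_\tau\leq C_0$, with $C_0$ independent of $\tau$. Second, $\mathcal E_\tau/w\to0$ as $\tau\to0$, uniformly outside any neighbourhood of $E$.

A small multiple $F_1$ of the function in Lemma \ref{spread}.3 satisfies
\[
\cC(F_1)\geq(3c_1w-c_0\mathbf 1_U)g_0
\]
for some $c_1>0$.

Next, let $s_j=|v_j|$ and $\bar s_j=(s_j^2+\eta^2)^{1/2}$. On a fixed small neighbourhood of $E_j$ we have $\nabla^2\bar s_j\geq-Cg_0$ and $\Delta\bar s_j\geq\bar s_j^{-1}-C$, uniformly in $\eta$. Let $F_2$ be $\kappa$ times the sum of the $\bar s_j$, cut off in these neighbourhoods. Choose $\kappa$ so small that $\cC(F_2)\geq-c_1wg_0$ everywhere, for all small $\eta$. Then choose $\eta$ so small that $\cC(F_2)\geq C_0g_0$ on a neighbourhood $\Omega$ of $E$.

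Finally, choose $\tau$ so that $\mathcal E_\tau\leq c_1w$ outside $\Omega$. Then $\mu=\mu_\tau$ and $F=F_1+F_2$ have the required properties.
\end{proof}

\subsection{The linearized equation}

We now allow any $k\geq2$. Fix angular forms $\vartheta_j$ for the spheres $E_j$. Let $G$ be a compact group of isometries that contains the circle generated by $\partial_\phi$ and permutes the tensors $\xi_j\otimes\vartheta_j$.

\begin{proposition}\label{solve}
Let $f$ be a $G$-invariant distributional symmetric $2$-tensor with $Bf=0$, smooth and rapidly decreasing outside a compact set. There exist $\nu\in\bb R^{k-1}$ and a tensor $h$, with $h$ and $\Theta_\nu$ invariant under $G$, such that
\[
\cL h+\sigma(\nu)=f,\qquad Bh=0 .
\]
The tensor $h$ is smooth wherever $f$ is. At infinity it is homogeneous of degree $-4$, up to $O(r^{-5})$.
\end{proposition}

\begin{proof}
Let $\cK$ be the space of solutions of $\Delta_L\kappa=0$ that are $O(r^{-1})$. We use the standard Fredholm theory on ALE spaces \cite{Bar}. The space $\cK$ is finite-dimensional, and its elements are $O(r^{-2})$. A smooth rapidly decreasing tensor is of the form $\Delta_Lh$, with $h=O(r^{-1})$, if and only if it is orthogonal to $\cK$. A local parametrix extends this statement to the distributions considered here.

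\textbf{Step 1: the cokernel.} Let $\kappa\in\cK$. Then $\tr\kappa$ and $B\kappa$ are harmonic and decay, so they vanish. On a hyperk\"ahler $4$-orbifold, a trace-free symmetric tensor can be written as $\sum_{a=1}^3\alpha_a\circ\omega_a$, with $\alpha_a$ anti-self-dual. Under this identification, $-\Del_L$ acts on each $\alpha_a$ as the Hodge Laplacian \cite[Chapter 12]{Bes}.

Integration by parts shows that the forms $\alpha_a$ associated with $\kappa$ are closed. Closedness excludes a leading term of order $r^{-2}$, so $\alpha_a=O(r^{-3})$. If such a form $\alpha$ has zero integral over every $E_j$, then it is exact. It has a primitive which is $O(r^{-2})$, since the first real cohomology of the end vanishes. Hence $\int|\alpha|^2=-\int\alpha\wedge\alpha=0$.

Thus each $\alpha_a$ is determined by its periods, and is therefore invariant under $\partial_\phi$. If $\kappa$ is invariant too, then $\alpha_2=\alpha_3=0$. In this case the trace $\tr^\perp\kappa$ on the normal planes of $E_j$ integrates to a fixed non-zero multiple of $\int_{E_j}\alpha_1$. So the map
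\begin{equation}\label{periods}
\kappa\longmapsto\Big(\int_{E_j}\tr^\perp\kappa\Big)_j
\end{equation}
is injective on the invariant part of $\cK$.

\textbf{Step 2: the effect of the angles.} We claim that
\begin{equation}\label{pair}
\int_N\langle\sigma(\nu),\kappa\rangle=2\pi\sum_j\nu_j\int_{E_j}\tr^\perp\kappa\qquad\text{for }\kappa\in\cK .
\end{equation}
By linearity, assume that $\nu_j=1$ and that the other entries vanish. Off $E_j$ we have $\sigma(\nu)=\cL k_j$, where $k_j=\xi_j^\flat\otimes\vartheta_j+\vartheta_j\otimes\xi_j^\flat$. With $s=|\xi_j|$, the tensor $k_j$ equals $2s^2d\theta^2$ plus a smooth tensor vanishing on $E_j$.

The tensor $k_j^\delta=(1-\chi(s/\delta))k_j$ is smooth and compactly supported, so $\int\langle\cL k_j^\delta,\kappa\rangle=0$. On $\{s\leq2\delta\}$, up to an error $O(\delta^{-1})$, the tensor $\cL k_j^\delta$ is the normal projection times the variation of the Gauss curvature of
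\[
ds^2+\big(1+\lambda(1-\chi(s/\delta))\big)^2s^2d\theta^2
\]
at $\lambda=0$. This variation has integral $-2\pi$ over the normal plane. Letting $\delta\to0$ proves \eqref{pair}.

\textbf{Step 3: solution and decay.} By \eqref{pair} and the injectivity of \eqref{periods}, we can choose $\nu$ so that $f-\sigma(\nu)$ is orthogonal to the invariant part of $\cK$. After averaging over $G$, both $\Theta_\nu$ and $f-\sigma(\nu)$ are invariant, and the latter is orthogonal to all of $\cK$. Let $h=O(r^{-1})$ be an invariant solution of
\[
\Delta_Lh=-2(f-\sigma(\nu)).
\]
Then $Bh$ is harmonic and decays, so it vanishes. By \eqref{lin}, $\cL h=f-\sigma(\nu)$.

On the end, $g_0=g_e+O(r^{-4})$. The equation gives first $h=O(r^{-2})$, and then $\Delta_{g_e}h=O(r^{-8})$. Therefore $h$ is a sum of harmonic terms of degrees $-2,-3,-4$, up to $O(r^{-5})$. The term of degree $-3$ vanishes because the flow of $\partial_\phi$ contains $-I$. The term of degree $-2$ is $Ar^{-2}$ for a constant matrix $A$. The condition $Bh=0$ forces $A=\frac12(\tr A)I$, hence $A=0$.
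\end{proof}

\subsection{Toric manifolds with positive Ricci curvature}

Let $\Lambda\subset\bb R^2$ be a lattice containing $\bb Z^2$. The group $\Gamma_\Lambda=\Lambda/\bb Z^2$ acts diagonally on $\bb C^2$. Write $\beta(v)=v^1+v^2$, and consider the open triangle
\[
\mathcal T=\{v:v^1>0,\ v^2>0,\ \beta(v)<1\}.
\]
We call $\Lambda$ \emph{admissible} if $\mathcal T$ contains at least two primitive vectors of $\Lambda$. In that case, let $u_0$ and $u_k$ be the primitive vectors on the two positive axes. Let $u_1,\dots,u_{k-1}$ be the primitive vectors in $\mathcal T$, in angular order. Thus $k\geq3$.

The triangle with vertices $0,u_{j-1},u_j$ contains no other lattice point, so $u_{j-1},u_j$ form a basis of $\Lambda$. These vectors therefore define a smooth toric resolution $M_\Lambda$ of $\bb C^2/\Gamma_\Lambda$. Concretely, $M_\Lambda$ is $\mathcal H\times(\bb R^2/2\pi\Lambda)$, with the circle generated by $u_j$ collapsed over the $j$-th interval of the axis. We again call $E_j$ the surface over this interval. The manifold $M_\Lambda$ is simply connected.

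\begin{thm}\label{toric}
If $\Lambda$ is admissible, then $M_\Lambda$ carries a complete edge metric $\bar g$, invariant under the torus and $\iota$, with the following properties.
\begin{enumerate}
\item The angles along $E_1,\dots,E_{k-1}$ are less than $2\pi$. The angles along the non-compact surfaces $E_0,E_k$ are $2\pi\beta(u_0)$ and $2\pi\beta(u_k)$.
\item $cw\bar g\leq\Ric\leq Cw\bar g$.
\item Outside a compact set, $\bar g$ is the quotient by $\Gamma_\Lambda$ of a smooth metric
\begin{equation}\label{end}
g_e+H_0-2c_0r^{-q}g_e .
\end{equation}
Here $c_0>0$, and $H_0$ is homogeneous of degree $-4$ and solves the Euclidean linearized equation $\cL_{g_e}H_0=0$.
\end{enumerate}
If $\Lambda$ is symmetric under the exchange of the coordinates, then $\bar g$ can be chosen invariant under this exchange.
\end{thm}

\begin{proof}
Let $(N,g_0)$ be the Gibbons--Hawking orbifold with $v_j=u_j/\beta(u_j)$. Choose angular forms such that the tensors $\xi_j\otimes\vartheta_j$ are invariant under $T$ and $\iota$. Take $\mu,F$ from Proposition \ref{source}, and take $h,\nu$ from Proposition \ref{solve} with $f=\mu$. For small $\lambda>0$, set
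\[
g_\lambda=\big(g_0+\lambda(h-2Fg_0)\big)^{\lambda\nu}.
\]
We use \eqref{taylor} on a compact set, and the bound $h-2Fg_0=O(r^{-4})$ outside it. This gives
\[
\big|\Ric(g_\lambda)-\lambda(\mu+\cC(F))\big|\leq C\lambda^2r^{-10}.
\]
Since $q+2<10$, property 2 holds for small $\lambda$.

The coefficients of $g_\lambda$ do not depend on the angular variables. We may thus divide these variables by $2\pi\Lambda$, instead of by the lattice defining $N$. Since $u_j=\beta(u_j)v_j$, we obtain an edge metric on $M_\Lambda$ with angles $2\pi\beta(u_j)(1+\lambda\nu_j)$, where $\nu_0=\nu_k=0$. For small $\lambda$, property 1 holds.

At infinity, $g_\lambda$ equals an expression \eqref{end} up to $O(r^{-5})$. The equation for $H_0$ is the leading order of $\Ric(g_0)=0$ and of $\cL h=\mu-\sigma(\nu)$. Multiply the remainder by $\chi(r/R)$. On $\{r\geq R\}$, the resulting Ricci tensor differs from $c_0\cC(r^{-q})$ by at most $Cr^{-7}$, with $C$ independent of $R$. So property 2 survives for $R$ large, and property 3 holds.

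In the symmetric case, choose the points $z_i$ symmetrically. Then $(z,\psi)\mapsto(-z,-\psi)$ is an isometry of $g_0$ that exchanges $x_1$ and $x_2$. We symmetrize $\mu$, $F$ and the angular forms, and add this isometry to the group in Proposition \ref{solve}.
\end{proof}

\section{Flat cones as Ricci limits}\label{S5}

Let $\Gamma\subset O(4)$ be finite and act freely on $S^3$. After conjugation in $O(4)$, we may assume that $\Gamma\subset U(2)$ \cite[Section 4.4]{Thu}. If $\Gamma$ is conjugate to a subgroup of $SU(2)$, Theorem \ref{main} follows from Kronheimer's construction of simply connected Ricci-flat ALE manifolds \cite{Kro}. From now on we exclude this case.

Let $Z\subset\Gamma$ be the subgroup of scalar matrices, and let $\overline\Gamma=\Gamma/Z\subset SO(3)$. If $\overline\Gamma$ is cyclic, then $\Gamma$ is abelian, hence diagonalizable and cyclic. Otherwise $\overline\Gamma$ is dihedral or polyhedral, by which we mean tetrahedral, octahedral or icosahedral.

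\begin{lemma}\label{groups}
If $\overline\Gamma$ is not cyclic, then $|Z|=2m$ with $m\geq2$. If $\overline\Gamma$ is polyhedral, then $m\geq3$.
\end{lemma}

\begin{proof}
The group $\Gamma$ has even order, and by freeness its only involution is $-I$. So $|Z|=2m$, and $\det^m$ descends to a character of $\overline\Gamma$.

A lift of an involution of $\overline\Gamma$ has eigenvalues $\pm\lambda$, with $\lambda^2\in Z$. By freeness $\lambda\notin Z$, so $\lambda^{2m}=-1$. The character thus takes the value $(-1)^{m+1}$ on every involution. A polyhedral group contains three involutions with trivial product, so in that case $m$ is odd.

Suppose that $m=1$. Then $\det$ is trivial on the involutions of $\overline\Gamma$. An element of order three has a lift of order three. Its eigenvalues are distinct and different from $1$, so its determinant is $1$. Elements of order two and three generate $\overline\Gamma$. Hence $\Gamma\subset SU(2)$, which we excluded.
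\end{proof}

\subsection{Cyclic and dihedral groups}

\begin{proof}[Proof of Theorem \ref{main} for cyclic $\Gamma$]
We have $\Gamma=\Gamma_\Lambda$ with $\Lambda=\bb Z^2+\bb Z\frac1\ell(1,b)$, where $0<b<\ell$ is coprime to $\ell$. The cases $b=1$ and $b=\ell-1$ are conjugate in $O(4)$ to subgroups of $SU(2)$, so $1<b<\ell-1$.

Let $b'\in(0,\ell)$ be the inverse of $b$ modulo $\ell$. Then $\frac1\ell(1,b)$ and $\frac1\ell(b',1)$ are distinct primitive vectors in $\mathcal T$, so $\Lambda$ is admissible. Also $u_0=e_1$ and $u_k=e_2$. The metric of Theorem \ref{toric} is therefore singular only along the compact spheres, and Proposition \ref{edge} completes the proof.
\end{proof}

Together with Kronheimer's metrics, this shows that Proposition \ref{point} applies to every singular point with cyclic local group. The manifolds inserted are simply connected. By van Kampen's theorem, resolving such points in a simply connected space gives a simply connected space.

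\begin{proof}[Proof of Theorem \ref{main} for dihedral $\overline\Gamma$]
In a suitable basis, the diagonal matrices form a cyclic subgroup $\Gamma_\Lambda\subset\Gamma$ of index two, and the other elements are anti-diagonal. So $\Lambda$ is symmetric. The group $\Gamma_\Lambda$ is not scalar. It is not contained in $SU(2)$, because it contains $Z$ and $m\geq2$.

The previous proof thus gives a smooth metric on $M_\Lambda$ satisfying \eqref{decay}, invariant under the torus and the exchange of coordinates. In particular, $\Gamma/\Gamma_\Lambda$ acts by an isometric involution, which covers the reflection $z\mapsto-z$ of $\mathcal H$.

Over the ray $\{z=0,\varrho>0\}$, the involution acts on each torus as it does near infinity, hence freely. The orbit over the endpoint of the ray is a point or a circle, and in the latter case the involution reflects it. So the fixed set is finite and non-empty. The quotient is therefore a simply connected ALE orbifold with group $\Gamma$, satisfying \eqref{decay}, whose local groups are $\{\pm I\}$. We resolve its singular points by Proposition \ref{point}, keeping $\Ric>0$.
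\end{proof}

\subsection{Polyhedral groups}

\begin{proof}[Proof of Theorem \ref{main} for polyhedral $\overline\Gamma$]
Let $(N,g_0)$ be the Eguchi--Hanson manifold, with its sphere $E$, and let $G\subset U(2)/\{\pm I\}$ be generated by $\Gamma$ and the scalar matrices. The group $\Gamma/\{\pm I\}$ acts freely off $E$. The quotient $N/\Gamma$ is an orbifold with isolated cyclic singular points, equipped with an edge metric of angle $2\pi/m$ along $E/\overline\Gamma$. It retracts onto this sphere, so it is simply connected.

Choose $p\in E$ whose stabilizer in $\overline\Gamma$ has order $\ell\geq3$. Let $P$ be the $\Gamma$-orbit of $p$, and let $d$ be the distance from $P$. We shall insert a manifold from Theorem \ref{toric} at the image of $p$, and use it as a source of positive Ricci curvature.

\textbf{Step 1: the local model.} The stabilizer of $p$ in $U(2)/\{\pm I\}$ is a $2$-torus. Take normal coordinates $(x_1,x_2)$ at $p$ in which it acts in the standard way, $E=\{x_1=0\}$, and complex conjugation is an isometry. We transport these coordinates to the other points of $P$ by $\Gamma$.

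The stabilizer of $p$ in $\Gamma/\{\pm I\}$ is a group $\Gamma_\Lambda$ of order $m\ell$. The primitive vectors of $\Lambda$ on the axes are $e_1/m$ and $e_2$, the latter by freeness. Hence $\Lambda$ has a basis
\[
\frac{e_1}m,\qquad u=\frac1\ell\Big(\frac bm\,e_1+e_2\Big),\qquad 0<b<\ell .
\]
The vectors $u$ and $u+e_1/m$ are primitive. Since $m,\ell\geq3$,
\[
\beta(u)<\beta(u+e_1/m)\leq\frac1\ell\Big(\frac{2\ell-1}3+1\Big)<1 .
\]
So $\Lambda$ is admissible. Let $\bar g$, $H_0$ and $c_0$ be given by Theorem \ref{toric}, with \eqref{end} valid for $r\geq R_0$.

\textbf{Step 2: extension of $H_0$.} Choose a $G$-invariant angular form $\vartheta$ for $E$ that equals $d\arg x_1$ near each point of $P$. Then $\sigma(\nu)=0$ near $P$. We claim that there are $\nu\in\bb R$ and a $G$-invariant tensor $H$ on $N\setminus P$ with
\begin{equation}\label{H}
\cL H+\sigma(\nu)=0,\qquad H=H_0+O(d^{-3})\ \text{ near }P,\qquad H=O(d^{-4})\ \text{ at infinity}.
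\end{equation}

Let $\tilde H$ be the sum of copies of $H_0$ at the points of $P$, cut off by $\chi(d/d_0)$ for a small $d_0$. Set $f=\cL\tilde H$ on $N\setminus P$. Then $Bf=0$. Since $g_0=g_e+O(d^2)$ and $\cL_{g_e}H_0=0$, we have $f=O(d^{-4})$.

Extend $f$ to a distribution $\hat f$, by setting near $p$
\[
\hat f(\varphi)=\int\big\langle f,\ \varphi-\chi(d/d_0)\varphi(p)\big\rangle,
\]
where $\varphi(p)$ is extended with constant coefficients. The distribution $B\hat f$ is supported on $P$. Integration by parts shows that it annihilates vector fields $X$ with $X(p)=0$ and $\nabla X(p)=0$. So near $p$ it has the form
\[
X\longmapsto\langle a,X(p)\rangle+\langle A,\nabla X(p)\rangle .
\]
It is invariant under the torus and complex conjugation, which forces $a=0$ and $A$ to be symmetric. The map $A'\mapsto A'-\frac12(\tr A')g_0$ is invertible on symmetric tensors. Hence, after adding to $\hat f$ invariant terms $A'\delta_p$, we have $B\hat f=0$.

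Proposition \ref{solve} now gives $h$ and $\nu$ with $\cL h+\sigma(\nu)=-\hat f$ and $Bh=0$. Near $p$ we have $\Delta_Lh=2\hat f$. A local fundamental solution $\mathcal G(x,y)$ of $\Delta_L$ is bounded by $C|x-y|^{-2}$, and its gradient by $C|x-y|^{-3}$. We apply $\hat f$ to $\mathcal G(x,\cdot)$, and split the integral at $d(y)=d(x)/2$. This yields
\[
|h(x)|\leq Cd(x)^{-2}|\log d(x)| .
\]
Interior estimates give $h=O(d^{-3})$. So $H=\tilde H+h$ satisfies \eqref{H}.

\textbf{Step 3: gluing.} Add to $c_0\sum_{y\in P}\Psi_y$ a small multiple of the function in Lemma \ref{spread}.3, with $U$ a small neighbourhood of $P$. We obtain a $G$-invariant function $F$ on $N\setminus P$ such that $F=O(d^{-q})$, the difference $F-c_0d^{-q}$ is smooth near $P$, and $\cC(F)\geq cd^{-q-2}g_0$. On $\{d\geq R_0\epsilon\}$, set
\[
g_\epsilon=g_0+\epsilon^4H-2\epsilon^qFg_0 .
\]
In the coordinates $x/\epsilon$, the tensors $\epsilon^{-2}g_\epsilon$ converge smoothly to \eqref{end} on compact subsets of $\{r\geq R_0\}$.

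Pass to the quotient by $\Gamma$. Replace $\{d<R_0\epsilon\}$ by the corresponding region of $(M_\Lambda,\epsilon^2\bar g)$, and interpolate between the two metrics on $\{R_0\epsilon\leq d\leq2R_0\epsilon\}$ with a radial cut-off. We obtain an edge metric on an orbifold $X$. Its edges are the compact spheres of $M_\Lambda$, and a central sphere that continues $E_0\subset M_\Lambda$.

Extend $\vartheta$ over the inserted region as a torus-invariant angular form for the central sphere, independent of $\epsilon$ in the rescaled coordinates. (On the quotient we normalize the generator and the form so that $\xi\otimes\vartheta$ is unchanged.) Apply the change of angle with parameter $\epsilon^4\nu$ along the central sphere, and call the result $\hat g_\epsilon$. All its angles are less than $2\pi$ for small $\epsilon$.

We check that $\Ric(\hat g_\epsilon)>0$. Near $P$ and outside the inserted region, $\vartheta$ is closed. There the change of angle is locally a pull-back by a diffeomorphism, so it does not affect positivity. Let $R\geq2R_0$ be large. On $\{d\geq R\epsilon\}$, equation \eqref{H}, Taylor expansion near $P$ and at infinity, and \eqref{taylor} elsewhere give
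\[
\Ric(\hat g_\epsilon)\geq\big(c\,\epsilon^qd^{-q-2}-C\epsilon^8d^{-10}\big)g_0 .
\]
The constants are independent of $R$ and of small $\epsilon$. So the right-hand side is positive once $R$ is fixed large enough. On the remaining region, $\epsilon^{-2}\hat g_\epsilon$ converges to $\bar g$, smoothly in the local representatives. By Theorem \ref{toric}.2, its Ricci curvature has a positive lower bound there for small $\epsilon$.

Fix such an $\epsilon$. At infinity, $\hat g_\epsilon$ is ALE with group $\Gamma$ and satisfies \eqref{decay}. Proposition \ref{edge} makes it a smooth orbifold metric with $\Ric>0$. The remaining singular points of $X$ are cyclic, and we resolve them by Proposition \ref{point}. Both operations take place in a compact set, so \eqref{decay} holds on the resulting simply connected manifold.
\end{proof}

\subsection{Orbifolds and higher dimensions}

\begin{proof}[Proof of Theorem \ref{orb}]
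The local group of an isolated singular point acts freely on $S^3$. By Theorem \ref{main}, Proposition \ref{point} applies at each of the finitely many singular points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
For $n=4$ the assertions follow from \eqref{decay}. Let $k=n-4\geq1$. For a metric $\hat g$ and a function $\varphi$ on $M$, consider
\[
g_n=e^{-k\varphi}\hat g+e^{2\varphi}g_{\bb R^k}.
\]
By \eqref{conf} and the warped product formulas, its Ricci tensor has no mixed terms, and its two blocks are
\begin{equation}\label{warp}
\Ric(\hat g)+\frac k2(\Delta_{\hat g}\varphi)\hat g-\frac{k(k+2)}2\,d\varphi^2
\qquad\text{and}\qquad
-e^{(k+2)\varphi}(\Delta_{\hat g}\varphi)\,g_{\bb R^k}.
\end{equation}

Let $\varphi_0>0$ be the decaying solution of $\Delta_g\varphi_0=-w$. Then $\varphi_0=ar^{-2}+O(r^{-3})$ for a constant $a$. By \eqref{eig}, in Euclidean space $\cC(r^{-4})=48r^{-6}dr^2$. Therefore
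\[
\cC(\varphi_0^2)=12\,d\varphi_0^2+O(r^{-7}).
\]
For small $\lambda>0$, take
\[
\varphi=\lambda\varphi_0,\qquad\hat g=\exp\Big(-\frac{k(k+2)}{12}\varphi^2\Big)g .
\]
By \eqref{conf}, this conformal change cancels the term $d\varphi^2$ in \eqref{warp}, up to $O(\lambda^2r^{-7})$. So the first block is $\Ric(g)+O(\lambda w)$. Also
\[
-\Delta_{\hat g}\varphi=\lambda w\,(1+O(\lambda^2)).
\]
Fixing $\lambda$ small, we get $cwg_n\leq\Ric(g_n)\leq Cwg_n$. This gives positivity and pinching.

The metric $g_n$ has bounded curvature and is bi-Lipschitz to the product metric. So it is complete and has Euclidean volume growth. Since $w$ is integrable on $M$, the integral of the scalar curvature over a ball of radius $t\geq1$ is at most $Ct^{n-4}$. Thus \eqref{yau} is $O(r^{-2})$.

Finally, $\varphi>0$, and $\varphi\to0$ at infinity in $M$. Hence $g_n\geq e^{-k\varphi}\hat g+g_{\bb R^k}$, and the ratio of the two sides tends to $1$ away from the core of $M$. It follows that the rescalings of $g_n$ converge to $(\bb R^4/\Gamma)\times\bb R^k$.
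\end{proof}

\end{document}
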